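\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Birationality on irregular varieties with $K\equiv 0$]{On optimal birationality bounds for irregular varieties with numerically trivial canonical bundle}
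\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety with $K_X\equiv 0$ whose Albanese fibers have dimension $d$, let $L$ be a nef and big divisor, and let $T\equiv 0$. Denote by $b(d)$ the least odd integer $\geq\max\{3,d+1\}$. We prove that $|mL+T|$ is birational for all $m\geq b(d)$ if $d\leq 5$ or if $L$ is effective, and for all $m\geq b(\dim X)$ with no further assumption. Both bounds are optimal in every dimension. In particular, $m\geq 5$ suffices for all fourfolds and all irregular fivefolds, and the optimal bound for irregular varieties of even dimension $n$ is $n+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety with $K_X\equiv 0$ and let $L$ be a nef and big divisor on $X$. All large multiples of $L$ define birational maps, and one would like to know from which multiple on this happens. The answer should depend on the dimension and on the irregularity $q(X)=h^1(\OO_X)$. We write
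$$d=\dim X-q(X)$$
for the dimension of the fibers of the Albanese map. In low dimensions the following is known.

\begin{thm}[{\cite[Theorems 1.1, 1.2, 1.4, 6.1]{J}; see also \cite{Reider, Og}}]\label{known}
Let $X$ and $L$ be as above, $T\equiv 0$ a divisor, and $P\in\Pic^0(X)$.
\begin{enumerate}
\item If $\dim X\leq 2$, $\dim X=3$, or $\dim X=4$, then $|mL+T|$ is birational for $m\geq 3$, $m\geq 5$, or $m\geq 10$ respectively.
\item If $X$ is an irregular threefold, then $|mL+P|$ is birational for $m\geq 3$.
\item If $d\leq 1$, $d=2$, or $d=3$, then $|mL+P|$ is birational for $m\geq 3$, $m\geq 4$, or $m\geq 6$ respectively. If $d=3$ and $L$ is ample, then $m\geq 5$ suffices.
\end{enumerate}
\end{thm}

Part (2) is the main theorem of C. Jiang's paper \cite{J}, and its proof rests on the projective models of surfaces of Kodaira dimension zero. In arbitrary dimension, K\"uronya and Mustopa \cite{KuMu} studied global generation on varieties with $K\equiv 0$. Recently Han \cite{Han} obtained bounds for freeness and birationality of adjoint systems which are linear in the dimension, with leading constant $1.776\ldots$, and Fujita's freeness conjecture was proved in \cite{OAI}.

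Let $b(d)$ be the least odd integer $\geq \max\{3,d+1\}$, so that
$$b(0)=b(1)=b(2)=3,\qquad b(3)=b(4)=5,\qquad b(5)=b(6)=7,\quad\dots$$
Our main result extends Jiang's theorem to all dimensions.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety with $K_X\equiv 0$, $d=\dim X-q(X)$, $L$ a nef and big divisor, and $T\equiv 0$ a divisor. Let $k_0$ be a positive integer with $|k_0L|\neq\emptyset$. Then $|mL+T|$ is birational for all
$$m\geq\max\{b(d),\,d+k_0\}.$$
Consequently:
\begin{enumerate}
\item if $d\leq 5$, or if $|L|\neq\emptyset$, then $|mL+T|$ is birational for all $m\geq b(d)$;
\item if $d\geq 6$, then $|mL+T|$ is birational for all $m\geq\lfloor 3d/2\rfloor$.
\end{enumerate}
\end{thm}

Thus the bounds $4$ and $6$ in Theorem \ref{known}(3) drop to $3$ and $5$, ampleness is not needed, and every numerically trivial twist is allowed. The number $b(d)$ cannot be lowered for any $d\geq 0$ and $q(X)\geq 1$, even when $L$ is ample and effective.

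\begin{example}\label{ex}
\begin{enumerate}
\item Let $d\geq 2$. Consider the Fermat hypersurface
\begin{align*}
F&=(2d+2)\subset\bP(1^{d+1},d+1)&&\text{if $d$ is even},\\
F&=(2d+4)\subset\bP(1^{d},2,d+2)&&\text{if $d$ is odd}.
\end{align*}
It avoids the singular points of the ambient space. It is a smooth $d$-fold with $K_F\sim 0$ and $q(F)=0$, and $H=\OO_F(1)$ is ample and effective. The last variable has weight $b(d)$, so the map given by $|(b(d)-1)H|$ is invariant under changing the sign of this variable and is not birational. The same then holds on the product of $(F,H)$ with any polarized abelian variety.
\item For $d=1$, take a bielliptic surface whose Albanese map has a section, and let $L$ be the sum of a section and a fiber. Then $2L$ has degree $2$ on the elliptic fibers, so $|2L|$ is not birational. Again we may multiply by an abelian variety. For $d=0$, take a principally polarized abelian variety.
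\end{enumerate}
\end{example}

On the way we find the optimal bound in terms of the dimension alone. In particular, the number $10$ in Theorem \ref{known}(1) can be replaced by $5$.

\begin{thm}\label{main2}
Let $X$ be a smooth projective $n$-fold with $K_X\equiv 0$, $L$ a nef and big divisor, and $T\equiv 0$ a divisor. Then $|mL+T|$ is birational for all $m\geq b(n)$.
\end{thm}

\begin{cor}\label{irr}
Assume moreover that $X$ is irregular and $n\geq 2$. If $n$ is even, or $n\leq 5$, or $|L|\neq\emptyset$, then $|mL+T|$ is birational for all $m\geq 2\lfloor n/2\rfloor+1$.
\end{cor}

Both statements are optimal by Example \ref{ex}. One expects the bound $b(d)$ to hold with no assumption at all, and we do not prove this. The case left open is $d\geq 6$ and $|L|=\emptyset$. Kawamata's effective non-vanishing conjecture predicts that it does not occur; for manifolds with $K\equiv 0$ this conjecture is, as far as we know, still open (see \cite{CJ}).

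The proof uses no classification. In Section 3 we lift birationality from an Albanese fiber to $X$. The method of J. A. Chen and Hacon \cite{CH1, CH2}, as applied in \cite{J}, costs one extra copy of $L$. We avoid this loss by using that the systems $|mL+P|$, $P\in\Pic^0(X)$, are translates of each other under $\Aut^0(X)$. On the fiber we then need one multiple of $L$ to be birational and a smaller multiple to be free. Section 4 provides both, with sharp bounds. It is built on the minimization method of \cite{OAI}. The theorem of \cite{OAI} itself is not enough, because we need singular varieties, freeness one step below Fujita's bound, and separation of points; so we give complete proofs. The theorems above are deduced in Section 5.

\section{Preliminaries}

We work over $\bC$ and follow \cite{KM} for singularities of pairs.

\subsection{Varieties with $K\equiv 0$}\label{K0}
Let $X$ be a smooth projective variety with $K_X\equiv 0$. The Albanese map $a\colon X\to A=\Alb(X)$ is smooth and surjective with connected fibers \cite[Theorem 8.3]{Ka}. Put $F=a^{-1}(0)$, so that $K_F\equiv 0$, and let $F_x$ be the fiber through $x\in X$. We identify $\Pic^0(A)$ with $\Pic^0(X)$. Let $B=\Aut^0(X)$ and let $\sigma\colon F\times B\to X$ be the map $(x,g)\mapsto gx$. The next lemma is well known.

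\begin{lem}\label{action}
\begin{enumerate}
\item $B$ is an abelian variety, and there is an isogeny $\pi\colon B\to A$ with $a(gx)=a(x)+\pi(g)$. Hence $F\times B\simeq X\times_AB$ and $\sigma$ is finite \'etale.
\item For every divisor $M$ on $X$ there is a divisor $M_B$ on $B$ such that $\sigma^*\OO_X(M)\simeq\OO_F(M)\boxtimes\OO_B(M_B)$. Hence $a_*\OO_X(M)$ is locally free, commutes with base change, and satisfies
$$\pi^*a_*\OO_X(M)\simeq H^0(F,\OO_F(M))\otimes\OO_B(M_B).$$
\item If $M$ is big, then the map $B\to\Pic^0(X)$, $g\mapsto g^*M-M$, is an isogeny.
\end{enumerate}
\end{lem}
\begin{proof}
The connected algebraic group $B$ acts on $A$ by translations, which defines $\pi$. By Yau's theorem $X$ has a Ricci-flat K\"ahler metric. Holomorphic vector fields and $1$-forms are parallel for it (cf. \cite{Be}), so the pairing between them is perfect. Thus the differential of $\pi$ is an isomorphism, and (1) follows.

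The class $g^*M-M$ lies in $\Pic^0(X)$, so it is trivial on the fibers of $a$. The seesaw theorem gives (2).

The map in (3) is a homomorphism of abelian varieties of equal dimension. The identity component of its kernel acts on the projective space $|jM|$ for every $j$. This action is trivial because $\mathrm{PGL}$ is affine. As $|jM|$ is birational for large $j$, this component acts trivially on $X$, so it is zero.
\end{proof}

If $c(j)$ is an even polynomial of degree $2e>0$ with leading coefficient $c_0$, then taking its $2e$-th finite difference gives
\begin{equation}\label{difference}
(2e)!\,c_0=(-1)^e\binom{2e}{e}c(0)+2\sum_{j=1}^e(-1)^{e-j}\binom{2e}{e-j}c(j).
\end{equation}
Part (3) of the following lemma is essentially due to Cao and Jiang \cite{CJ}.

\begin{lem}\label{Hilbert}
Let $F$ be a smooth projective variety of dimension $d\geq 1$ with $K_F\equiv 0$, $H$ a nef and big divisor on $F$, and $\chi(j)=\chi(F,\OO_F(jH))$.
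\begin{enumerate}
\item $\chi(-j)=(-1)^d\chi(j)$, and $h^0(F,M)=\chi(j)$ if $M\equiv jH$ with $j\geq 1$.
\item If $d$ is even, then $H^d$ is even.
\item The polynomial $\chi$ has no positive root if $d\leq 4$, and at most $\lfloor d/2\rfloor-1$ positive roots if $d\geq 5$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Riemann--Roch, Serre duality and Kawamata--Viehweg vanishing. Part (2) follows from \eqref{difference}, since $\binom{2e}{e}$ is even.

Part (3) is clear for $d=1$. For $d\geq 2$ put $s=\lfloor d/2\rfloor$ and write $\chi(j)=j^{d-2s}g(j^2)$, where
$$g(u)=\frac{H^d}{d!}u^s+\frac{c_2(F)\cdot H^{d-2}}{12\,(d-2)!}u^{s-1}+\cdots.$$
We have $c_2(F)\cdot H^{d-2}\geq 0$ by \cite{Mi}. So the sum of the roots of $g$ is $\leq 0$, and at most $s-1$ of them are positive. If $d=4$, then also $g(0)=\chi(\OO_F)\geq 0$ by the Beauville--Bogomolov decomposition \cite{Be}, so $g$ has no positive root.
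\end{proof}

\subsection{$IT^0$ sheaves}
A coherent sheaf $\FF$ on $A$ is $IT^0$ if no twist $\FF\otimes P$ with $P\in\Pic^0(A)$ has higher cohomology. Examples are ample line bundles and, by Kawamata--Viehweg vanishing, the sheaves $a_*\OO_X(M)$ with $M$ nef and big.

\begin{lem}[{\cite[Proposition 2.3]{CH1}}]\label{CH}
If $\FF$ is $IT^0$ and $\FF\to\bC(z)$ is a non-zero morphism to a skyscraper sheaf, then $H^0(A,\FF\otimes P)\to\bC(z)$ is non-zero for general $P\in\Pic^0(A)$.
\end{lem}

In particular, a non-zero $IT^0$ sheaf has $h^0(\FF)=\chi(\FF)>0$.

\subsection{Valuations and log canonical centers}
Let $Y$ be a projective klt variety. A \emph{log smooth model} $(Y',E)$ is a projective resolution $Y'\to Y$ with a simple normal crossing divisor $E$ containing the exceptional locus. A valuation is \emph{monomial} on $(Y',E)$ if it is obtained by giving real weights $w_i\geq 0$ to some components $E_i$ of $E$ along a component $S$ of their intersection. It can be computed from Taylor expansions at any point of $S$, the other coordinates having weight zero. Its log discrepancy is $A_Y(v)=\sum w_iA_Y(E_i)$. All valuations in this paper are monomial on some model, and the trivial valuation is allowed. Centers are closed subvarieties of $Y$. For a closed point $x\in Y$, let $\VV_x$ be the set of valuations whose center contains $x$.

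Given $(Y',E)$, every $v\in\VV_x$ has a \emph{retraction} $v'\in\VV_x$, which is monomial on $(Y',E)$ with weights $v(E_i)$. It agrees with $v$ on divisors supported on $E$, and $A_Y(v')\leq A_Y(v)$ (see \cite[Sections 3--5]{JM}).

\begin{lem}\label{lc center}
Let $\Delta$ be an effective $\mathbb R$-Cartier divisor such that $(Y,\Delta)$ is lc at $x$, and let $v\in\VV_x$. Then $v(\Delta)\leq A_Y(v)$. If equality holds and the center of $v$ is $\{x\}$, then $\{x\}$ is an lc center of $(Y,\Delta)$.
\end{lem}
\begin{proof}
Retracting to a log resolution of $\Delta$ and $\mathfrak m_x$ gives
$$A_Y(v)-v(\Delta)\geq\sum_i v(E_i)\bigl(A_Y(E_i)-\ord_{E_i}\Delta\bigr).$$
All terms on the right are non-negative. If $v(\mathfrak m_x)>0$, then some $E_i$ with $v(E_i)>0$ maps to $x$.
\end{proof}

\begin{thm}[{Ambro, Fujino; see \cite[Theorem 8.1]{Fu}}]\label{vanishing}
Let $\Delta$ be an effective $\mathbb R$-Cartier divisor such that $(Y,\Delta)$ is lc at $x$ and $\{x\}$ is an lc center. Let $M$ be a Cartier divisor with $M-K_Y-\Delta$ ample. Then $\OO_Y(M)$ has a section which is non-zero at $x$ and vanishes at all points where $(Y,\Delta)$ is not lc.
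\end{thm}

We recall the semicontinuity of log canonical thresholds.

\begin{lem}\label{lct}
Let $S$ be a variety, $\fa$ an ideal on $Y\times S$ with $\fa_s\neq 0$ for all $s\in S$, and $c>0$ a rational number. Then $\{(x,s)\mid \lct_x(\fa_s)\leq c\}$ is closed.
\end{lem}
\begin{proof}
The set is constructible, by generic log resolution and Noetherian induction. It is therefore enough to show that its preimage under any morphism from a smooth curve is closed, and we may assume that $S$ is this curve. If $(Y,\fa_s^c)$ is klt at $x$, then $(Y\times S,\fa^c)$ is klt on a neighborhood of $(x,s)$ by inversion of adjunction \cite[Theorem 5.50]{KM}. Hence the general fibers of this neighborhood are klt, as required.
\end{proof}

The summation formula \cite[Theorem 3.2]{Ta}, \cite[Corollary 2]{JoMi} says that non-zero ideals on $Y$ satisfy
\begin{equation}\label{sum}
\JJ\bigl((\fa_1+\dots+\fa_N)^c\bigr)=\sum_{c_1+\dots+c_N=c,\ c_i\geq 0}\JJ(\fa_1^{c_1}\cdots\fa_N^{c_N}).
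\end{equation}
It lets us replace several valuations by a single one. This use of the formula is in the spirit of Xu and Zhuang \cite{XZ}.

\begin{lem}\label{single}
Let $D_1,\dots,D_N$ be effective Cartier divisors on $Y$, and $(Y',E)$ a log smooth model such that $E$ contains their preimages. Let $E_j$ run over the components of $E$ whose image contains $x$, and let $c_j\geq 0$ be real numbers. Put
$$\alpha=\sum_jc_jA_Y(E_j),\qquad\lambda_i=\sum_jc_j\ord_{E_j}D_i.$$
Then there is $v\in\VV_x$ with $A_Y(v)\leq\alpha$ and $v(D_i)\geq\lambda_i$ for all $i$.
\end{lem}
\begin{proof}
Suppose first that the $c_j$ are rational. Discard the $D_i$ with $\lambda_i=0$; if none is left, take $v$ trivial. Choose an integer $M>0$ such that all $M/\lambda_i$ are integers, and put $\fa=\sum_i\OO_Y(-\frac M{\lambda_i}D_i)$. Assume that $(Y,\fa^{\alpha/M})$ is klt at $x$. By \eqref{sum}, the pair $(Y,\sum\frac{\gamma_i}{\lambda_i}D_i)$ is klt at $x$ for some $\gamma_i\geq 0$ with $\sum\gamma_i=\alpha$. So $A_Y(E_j)>\sum_i\frac{\gamma_i}{\lambda_i}\ord_{E_j}D_i$ for all $j$. Multiplying by $c_j$ and summing gives $\alpha>\alpha$, which is absurd. Hence there is a divisorial $v\in\VV_x$ with $v(\fa)=M$ and $A_Y(v)\leq\alpha$. Both $v$ and its retraction to $(Y',E)$ have the required properties.

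In general, approximate the $c_j$ by rational numbers. The resulting monomial valuations on $(Y',E)$ have bounded weights, because $Y$ is klt. Along a subsequence they have the same center on $Y'$ and their weights converge. The limit lies in $\VV_x$ and has the required properties.
\end{proof}

\subsection{Adapted bases}\label{bases}
Let $L$ be an ample Cartier divisor on $Y$. Put $R_k=H^0(Y,kL)$ and $N_k=\dim R_k$. A basis of $R_k$ is \emph{adapted} to a filtration if each step of the filtration is spanned by a part of the basis. Any two filtrations have a common adapted basis (see e.g. \cite[Lemma 3.1]{AZ}). A valuation $v$ defines the filtration $\{s\mid v(s)\geq\lambda\}$. If $N_k>0$ and $k>0$, we put
$$\mu_k(v)=\frac1{N_k}\sum_{i=1}^{N_k}e^{-v(s_i)/k}$$
for a basis $(s_i)$ adapted to $v$. This is the minimum of the right hand side over all bases.

\begin{lem}\label{BJ}
There is a sequence $\varepsilon_k\to 0$ of positive numbers such that, for every valuation $v$, the limit $\mu(v)=\lim_k\mu_k(v)$ exists and $\mu(v)\leq\mu_k(v)+\varepsilon_k$.
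\end{lem}
\begin{proof}
Consider a multiplicative filtration of $\bigoplus R_k$ whose jumping numbers on $R_k$ lie in $[0,k]$, and let $kS_k$ be their average. By Blum and Jonsson \cite[Lemmas 2.2 and 2.9]{BJ}, $S=\lim S_k$ exists and $S_k\leq S+\varepsilon_k$, where $\varepsilon_k\to 0$ does not depend on the filtration. Give $s\in R_k$ the order $k(1-e^{-v(s)/k})$. This filtration is multiplicative because $1-e^{-u}$ is concave, and it has $S_k=1-\mu_k(v)$.
\end{proof}

\section{Lifting birationality from the Albanese fibers}

We keep the notation of Subsection \ref{K0}. The aim of this section is the following criterion. The first two steps of the proof are the argument of Chen and Hacon (cf. \cite{CH2}, \cite[Section 3]{J}). The gain comes from the third step.

\begin{thm}\label{lift}
Let $M_1,M_2,M_3$ be divisors on $X$ such that each $a_*\OO_X(M_i)$ is a non-zero $IT^0$ sheaf. Put $M'=M_1+M_2$ and $M=M'+M_3$. Assume that $M'$ and $M$ are nef and big, that $|M'|_F|$ is base point free, and that $|M|_F|$ is birational. Then $|M|$ is birational.
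\end{thm}
\begin{proof}
We say that a linear system separates $x$ from $y$ if it has a member containing $x$ but not $y$. There is a $B$-invariant dense open set $U\subset X$ such that for every $x\in U$:
\begin{enumerate}
\item[(a)] $x\notin\Bs|M_i|_{F_x}|$ for $i=1,2,3$;
\item[(b)] $|M|_{F_x}|$ separates $x$ from every other point of $U\cap F_x$;
\item[(c)] the fiber $\Sigma_x$ through $x$ of the morphism defined by $|M'|_{F_x}|$ is finite.
\end{enumerate}
Indeed, $F$ has a dense open subset $U_F$ with these properties, and we may shrink it to make it invariant under the finite group $\ker\pi$. Take $U=\sigma(U_F\times B)$. The properties pass to all fibers, since $g^*D$ and $D$ are linearly equivalent on the fibers of $a$ for every divisor $D$ and every $g\in B$.

\smallskip
\emph{Step 1.} Let $x\in U$. By (a) and Lemma \ref{CH}, $x\notin\Bs|M_i+P|$ for general $P\in\Pic^0(X)$. The sum of two dense open subsets of $\Pic^0(X)$ is the whole group. Hence, for $D\in\{M',M\}$, we have $x\notin\Bs|D+P|$ for \emph{all} $P$. The exact sequence
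$$0\to a_*(\OO_X(D)\otimes\II_x)\to a_*\OO_X(D)\to\bC(a(x))\to 0$$
then shows that $a_*(\OO_X(D)\otimes\II_x)$ is $IT^0$.

\smallskip
\emph{Step 2.} Let $y\in U\setminus\{x\}$. Evaluation at $y$ gives a morphism
$$a_*(\OO_X(D)\otimes\II_x)\to\bC(a(y)).$$
It is non-zero if $y\notin F_x$, by (a), and also if $y\in F_x$ and $|D|_{F_x}|$ separates $x$ from $y$. In these cases $|D+P|$ separates $x$ from $y$ for general $P$, by Lemma \ref{CH}. We obtain:
\begin{enumerate}
\item[(i)] if $y\in U\setminus\{x\}$, then $|M+P|$ separates $x$ from $y$ for general $P$;
\item[(ii)] if $y\in U\setminus\Sigma_x$, then $|M+P|$ separates $x$ from $y$ for all $P$.
\end{enumerate}
For (ii), write $P=P_1+P_2$ with $P_1$ and $P_2$ general. Then add a member of $|M_3+P_2|$ avoiding $y$ to a member of $|M'+P_1|$ separating $x$ from $y$.

\smallskip
\emph{Step 3.} Since $\Sigma_x$ is finite, (i) and (ii) give a dense open set $V_x\subset\Pic^0(X)$ such that, for $P\in V_x$, the system $|M+P|$ separates $x$ from \emph{every} other point of $U$. By Lemma \ref{action}(3), $g^*M-M\in V_x$ for general $g\in B$. For such $g$, the system $|M|$ separates $gx$ from every other point of $gU=U$.

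By Step 1, $|M|$ defines a morphism $\phi$ on $U$. The set of $x\in U$ with $\phi^{-1}(\phi(x))=\{x\}$ is constructible, and we have just seen that it is dense in every $B$-orbit in $U$. So it contains a dense open subset of $U$, and $\phi$ is birational onto its image.
\end{proof}

\section{Freeness and birationality on varieties with $K\equiv 0$}

This section supplies the input on the fibers. No assumption is made on the irregularity.

\begin{thm}\label{fiber}
Let $X$ be a smooth projective variety of dimension $n\geq 1$ with $K_X\equiv 0$, $L$ a nef and big divisor, and $T\equiv 0$ a divisor. Put $r=n$ if $L^n\geq 2$, and $r=n+1$ if $L^n=1$. Then
\begin{enumerate}
\item $|mL+T|$ is base point free for all $m\geq r$;
\item $|mL+T|$ is birational for all $m\geq r+1$.
\end{enumerate}
\end{thm}

The functional used below was introduced in \cite{OAI} for smooth varieties. The ideas behind Lemma \ref{specialize}, the bounds on log discrepancies, Lemma \ref{Q} and Proposition \ref{point} also come from there. The additional ingredient is Lemma \ref{key}: \emph{every} basis adapted to a minimizer gives a divisor which is lc at the given point. We are therefore free to adapt the basis to a second filtration, as in the method of Abban and Zhuang \cite{AZ}. Two choices of this filtration give the two parts of the theorem.

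\subsection{Key lemma}
Apply the base point free theorem \cite[Theorem 3.3]{KM} to $L$, $L+T$ and $L+K_X$. It gives a birational morphism $f\colon X\to Y$ onto a normal projective variety such that $L$, $T$ and $K_X$ are pull-backs of Cartier divisors. We keep the names $L$ and $T$ on $Y$. Then $L$ is ample on $Y$, $K_Y\equiv 0$ and $K_X=f^*K_Y$. In particular $Y$ is klt, and $A_Y=A_X$.

We use the notation of Subsection \ref{bases}. Fix $l>0$ such that $jL$ is very ample on $Y$ for all $j\geq l$. There is a constant $C_1>0$ such that members of $|kL|$ on $X$ have multiplicity at most $C_1k$ at every point. An effective $\mathbb Q$-divisor on $X$ with all multiplicities at most $1$ is lc. So every valuation $v$ satisfies
\begin{equation}\label{alpha}
v(s)\leq C_1kA_Y(v)\qquad\text{for } 0\neq s\in R_k.
\end{equation}

Let $t>0$ be a real parameter and let $k\geq l$. For a basis $\bs=(s_i)$ of $R_k$, a valuation $v$ and a point $x\in Y$, put
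\begin{align*}
\Phi(\bs,v)&=\frac{A_Y(v)}t+\log\Bigl(\frac1{N_k}\sum_ie^{-v(s_i)/k}\Bigr),\\
\Phi_k(v)&=\min_{\bs}\Phi(\bs,v)=\frac{A_Y(v)}t+\log\mu_k(v),\qquad h_k(x)=\inf_{v\in\VV_x}\Phi_k(v).
\end{align*}
A \emph{minimizer for $(k,x)$} is a valuation $v\in\VV_x$ with $\Phi_k(v)=h_k(x)$. For a probability vector $p=(p_1,\dots,p_{N_k})$, put
$$\Delta(\bs,p)=\frac tk\sum_ip_i\dv(s_i)\equiv tL,\qquad\Ent(p)=-\sum_ip_i\log(N_kp_i).$$
Finally, let $p(\bs,v)$ be the probability vector proportional to $(e^{-v(s_i)/k})_i$.

\begin{lem}\label{key}
Let $k\geq l$ and $x\in Y$.
\begin{enumerate}
\item If $(Y,\Delta(\bs,p))$ is lc at $x$ and $v\in\VV_x$, then $\Ent(p)\leq\Phi(\bs,v)$. Equality holds only if $p=p(\bs,v)$ and $v(\Delta(\bs,p))=A_Y(v)$.
\item A minimizer for $(k,x)$ exists.
\item Let $v$ be a minimizer for $(k,x)$, $\bs$ any basis adapted to $v$, and $p=p(\bs,v)$. Then $(Y,\Delta(\bs,p))$ is lc at $x$, $v(\Delta(\bs,p))=A_Y(v)$, and $\Ent(p)=h_k(x)$.
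\end{enumerate}
\end{lem}
\begin{proof}
Strict concavity of the logarithm gives
$$\Ent(p)\leq\frac1k\sum_ip_iv(s_i)+\log\Bigl(\frac1{N_k}\sum_ie^{-v(s_i)/k}\Bigr),$$
with equality exactly for $p=p(\bs,v)$. The first term on the right is $v(\Delta(\bs,p))/t$. So (1) follows from Lemma \ref{lc center}.

For a basis $\bs$, let $\Pi(\bs)$ be the set of probability vectors $p$ such that $(Y,\Delta(\bs,p))$ is lc at $x$. Take a log resolution $(Y',E)$ of $\sum\dv(s_i)$, and let $E_j$ be the components of $E$ whose image contains $x$. Then $\Pi(\bs)$ is the compact polytope defined by
\begin{equation}\label{polytope}
\frac1k\sum_ip_i\ord_{E_j}(s_i)\leq\frac{A_Y(E_j)}t\qquad\text{for all }j.
\end{equation}
We claim that
\begin{equation}\label{duality}
\max_{p\in\Pi(\bs)}\Ent(p)=\min_{v\in\VV_x}\Phi(\bs,v).
\end{equation}
Some $s_i$ does not vanish at $x$. As $Y$ is klt, $\Pi(\bs)$ contains all probability vectors close to the corresponding vertex of the simplex, and so it contains a vector with positive entries. The function $-u\log u$ has infinite slope at $0$. Hence the point $p\in\Pi(\bs)$ where $\Ent$ is maximal has positive entries too. By Lagrange multipliers there are $c_j\geq 0$, which vanish unless \eqref{polytope} is an equality at $p$, such that $p$ is proportional to $(e^{-\lambda_i/k})_i$ with $\lambda_i=\sum_jc_j\ord_{E_j}(s_i)$. Put $\alpha=\sum_jc_jA_Y(E_j)$. Then $\frac1k\sum p_i\lambda_i=\alpha/t$, and so
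$$\Ent(p)=\frac\alpha t+\log\Bigl(\frac1{N_k}\sum_ie^{-\lambda_i/k}\Bigr).$$
Lemma \ref{single} gives $v\in\VV_x$ with $\Phi(\bs,v)\leq\Ent(p)$. Together with (1), this proves \eqref{duality}.

Only finitely many polytopes $\Pi(\bs)$ occur. Indeed, the variety of all bases is a finite union of locally closed pieces over each of which the divisors $\dv(s_i)$ have a simultaneous log resolution. After a further subdivision, the inequalities \eqref{polytope} are constant on each piece. Thus \eqref{duality} takes finitely many values as $\bs$ varies. The least of them is $h_k(x)$, which proves (2).

In the situation of (3) we have $\Phi(\bs,v)=h_k(x)$, so $v$ attains the minimum in \eqref{duality}. Now apply the equality case of (1) to the point of $\Pi(\bs)$ where $\Ent$ is maximal.
\end{proof}

\begin{lem}\label{specialize}
Let $k\geq l$, let $Z\subset Y$ be an irreducible closed subvariety, and let $c\in\mathbb R$. If $h_k<c$ on a dense open subset of $Z$, then $h_k<c$ on all of $Z$.
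\end{lem}
\begin{proof}
For rational numbers $\alpha>0$ and $\lambda_1\geq\dots\geq\lambda_{N_k}\geq 0$, let $W(\alpha,\lambda)$ be the set of $z\in Y$ for which there are $v\in\VV_z$ and a basis $\bs$ with $A_Y(v)\leq\alpha$ and $v(s_i)\geq\lambda_i$ for all $i$. The set $\{h_k<c\}$ is the union of those $W(\alpha,\lambda)$ with $\alpha/t+\log(\frac1{N_k}\sum e^{-\lambda_i/k})<c$. This union is countable, so it is enough to show that each $W(\alpha,\lambda)$ is closed: one of them will then contain $Z$.

We may assume $\lambda_1>0$. For a complete flag $V_1\subset\dots\subset V_{N_k}=R_k$ with base ideals $\mathfrak b_i$, put $\fa=\sum_{\lambda_i>0}\mathfrak b_i^{M/\lambda_i}$, where $M$ is a fixed sufficiently divisible integer. Then $z\in W(\alpha,\lambda)$ if and only if $\lct_z(\fa)\leq\alpha/M$ for some flag. We conclude by Lemma \ref{lct}, since the flag variety is projective.
\end{proof}

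\subsection{The choice of $t$}
By the definition of $r$, we can fix $t_0$ with
$$(n+1)(L^n)^{-1/n}<t_0<r+1.$$

\begin{lem}\label{bounds}
There is $\alpha_0>0$ such that the following hold for all $t\geq t_0$ and all $x\in Y$.
\begin{enumerate}
\item For $k\gg0$, every minimizer $v$ for $(k,x)$ has $A_Y(v)\geq\alpha_0$.
\item The sequence $h_k(x)$ has a finite limit.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $v_0\in\VV_x$ be the order of vanishing at a point of $f^{-1}(x)\subset X$, so that $A_Y(v_0)=n$. For $u\geq 0$, a basis $(s_i)$ of $R_k$ adapted to $v_0$ has at most $\binom{n+\lfloor uk\rfloor}{n}$ members with $v_0(s_i)\leq uk$. Therefore
$$\liminf_k\frac1{kN_k}\sum_iv_0(s_i)\geq\int_0^{(L^n)^{1/n}}\Bigl(1-\frac{u^n}{L^n}\Bigr)du=\frac n{n+1}(L^n)^{1/n}.$$
The right hand side equals $n/t_0+2\eta$ for some $\eta>0$. Using \eqref{alpha} and the inequalities $\log u\leq u-1$ and $e^{-u}\leq 1-u+u^2/2$, we get
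$$\Phi_k(\epsilon v_0)\leq-\epsilon\eta+\tfrac12(\epsilon nC_1)^2\qquad\text{for }\epsilon>0,\ k\gg0.$$
Fixing a small $\epsilon$ gives $h_k(x)\leq-c_0$ for $k\gg0$, with $c_0>0$ independent of $t$ and $x$. On the other hand $\Phi_k(v)\geq-C_1A_Y(v)$ by \eqref{alpha}. So we may take $\alpha_0=c_0/C_1$.

(2) Let $k\geq 2l$, let $v$ be a minimizer for $(k,x)$, and put $j=\lfloor k/(2+A_Y(v))\rfloor$. Choose $\tau\in R_{k-j}$ with $\tau(x)\neq0$. By \eqref{alpha}, $v\leq C_1k$ on $\tau R_j\setminus\{0\}$. Also, $v$ takes the value $0$ on $R_k$. Hence an adapted basis of $R_k$ has at least $\max\{1,N_j\}$ members with $v\leq C_1k$. Since $\max\{1,N_j\}$ is at least a fixed positive multiple of $(j+1)^n$, we get $\mu_k(v)\geq c(2+A_Y(v))^{-n}$ with $c>0$ independent of $k$. Comparison with the trivial valuation gives
$$0\geq h_k(x)\geq A_Y(v)/t-n\log(2+A_Y(v))+\log c.$$
So $A_Y(v)\leq C_2$ for a constant $C_2$ independent of $k$. By \eqref{alpha}, $\mu_k(v)\geq e^{-C_1C_2}$, and $h_k(x)$ is bounded. Lemma \ref{BJ} now gives
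$$\limsup_{i}h_i(x)\leq A_Y(v)/t+\log\mu(v)\leq h_k(x)+\log(1+\varepsilon_ke^{C_1C_2}).$$
Taking the lower limit over $k$ proves (2).
\end{proof}

The continuous function $\theta(t)=t\int_0^1u^ne^{(1-u)\alpha_0/t}du$ satisfies $\theta(r+1)>\frac{r+1}{n+1}\geq1$. \emph{From now on we fix $t$ with}
$$t_0<t<r+1\qquad\text{and}\qquad\theta(t)>1.$$
Given a minimizer $v$ for $(k,x)$ and $l\leq j\leq k$, put
$$Q_j=\sum_se^{-v(s)/k},$$
where $s$ runs over a basis of $R_j$ adapted to $v$. Put $Q_j=0$ for $j<l$.

\begin{lem}\label{Q}
Fix $x\in Y$ and integers $c\geq1$, $C\geq0$. For $k\gg0$, every minimizer for $(k,x)$ satisfies
$$\frac{tc}k\sum_{i\geq1}\frac{Q_{k-C-ic}}{Q_k}\geq\frac{1+\theta(t)}2>1.$$
\end{lem}
\begin{proof}
For $l\leq j\leq k$ we have $Q_j=N_j\mu_j(\frac jkv)$. Moreover $\Phi_j(\frac jkv)\geq h_j(x)$, with equality for $j=k$. By Lemma \ref{bounds}(1), it follows that
$$\frac{Q_j}{Q_k}\geq\frac{N_j}{N_k}\exp\Bigl(h_j(x)-h_k(x)+\Bigl(1-\frac jk\Bigr)\frac{\alpha_0}t\Bigr).$$
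Fix $\epsilon>0$. By Lemma \ref{bounds}(2), the right hand side is $u^ne^{(1-u)\alpha_0/t}+o(1)$ as $k\to\infty$, uniformly for $u=j/k\in[\epsilon,1]$. Comparing with Riemann sums and letting $\epsilon\to0$, we see that the expression in the lemma has lower limit at least $\theta(t)$.
\end{proof}

\subsection{Centers of minimizers}

\begin{prop}\label{point}
Fix $x\in Y$. For $k\gg0$, every minimizer for $(k,x)$ has center $\{x\}$.
\end{prop}
\begin{proof}
Let $v$ be a minimizer with center $Z\ni x$, and put $\delta=\dim Z$. By Lemma \ref{bounds}(1), $v$ is non-trivial, so $\delta<n$. Assume that $\delta\geq1$. We will show that $h_k(z)<h_k(x)$ for general $z\in Z$, as soon as $k$ exceeds a bound independent of $v$ and $z$. This contradicts Lemma \ref{specialize}.

\smallskip
\emph{Step 1: initial exponents.} Say that $v$ is monomial on $(Y',E)$, with positive weights $w_1,\dots,w_\kappa$ on $E_1,\dots,E_\kappa$ along a component $S$ of their intersection. Then $S$ maps onto $Z$. A general point $z\in Z$ is a smooth point of $Z$, and it is the image of a point $z'\in S$ which lies on no other component of $E$ and at which $S\to Z$ is smooth. Choose $\tau_0,\dots,\tau_\delta\in R_l$ with $\tau_0(z)\neq0$ such that the functions $u_i=\tau_i/\tau_0$ $(1\leq i\leq\delta)$ restrict to local parameters of $Z$ at $z$. Complete them to local parameters $y_1,\dots,y_{n-\delta},u_1,\dots,u_\delta$ of $Y'$ at $z'$ such that $y_i$ defines $E_i$ for $i\leq\kappa$. Put $w_i=0$ for $i>\kappa$.

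Trivialize $L$ near $z$ on $Y$, and expand sections at $z'$ in the monomials $y^\alpha u^\beta$. Order the exponents $(\alpha,\beta)\in\bN^{n-\delta}\times\bN^\delta$ first by $\langle w,\alpha\rangle$, then by $|\beta|=\sum\beta_i$, and then lexicographically. This is a well-order compatible with addition. Let $\nu(s)$ be the least exponent occurring in $s\neq0$. If $\nu(s)=(\alpha,\beta)$, then $v(s)=\langle w,\alpha\rangle$. Put
$$\Gamma_j=\nu(R_j\setminus\{0\}),\qquad\Gamma_j^\alpha=\{\beta\mid(\alpha,\beta)\in\Gamma_j\}.$$
We have $\Gamma_i+\Gamma_j\subset\Gamma_{i+j}$. Choosing one section for each element of $\Gamma_j$ gives a basis of $R_j$ adapted to $v$. Hence
\begin{equation}\label{slices}
Q_j=\sum_\alpha e^{-\langle w,\alpha\rangle/k}\,\#\Gamma_j^\alpha\qquad(l\leq j\leq k).
\end{equation}
Products of the $\tau_i$ show that $\{0,1\}^\delta\subset\Gamma^0_{nl}$.

\smallskip
\emph{Step 2: the slice $\alpha=0$.} For a finite set $G\subset\bN^\delta$ put $\rho(G)=(\delta!\,\#G)^{1/\delta}$. We claim that
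\begin{equation}\label{restricted}
\rho(\Gamma_j^0)\geq j-l^n-2l\qquad\text{for }j>l^n+2l.
\end{equation}
A section $s$ has $v(s)=0$ if and only if $s|_Z\neq0$. In that case $s|_S$ is pulled back from $Z$, so it is a series in $u$ alone, and $\nu(s)$ has $\alpha=0$. Thus $\#\Gamma_j^0$ is the rank of the restriction map $R_j\to H^0(Z,jL)$.

Embed $Z$ by $|lL|$. A general projection maps it birationally onto a hypersurface of degree $l^\delta(L^\delta\cdot Z)\geq l^\delta$ in $\bP^{\delta+1}$, whose equation we may take to be monic in the last variable. The monomials of degree $i$ whose last exponent is less than $l^\delta$ are then linearly independent on $Z$. For $i\geq l^\delta$ there are at least $l^\delta(i-l^\delta)^\delta/\delta!$ of them. So $\rho(\Gamma^0_{il})\geq il-l^{\delta+1}\geq il-l^n$. To get \eqref{restricted}, write $j=il+j'$ with $l\leq j'<2l$, and multiply by a section in $R_{j'}$ which does not vanish at $z$.

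\smallskip
\emph{Step 3: the other slices.} Let $G,G'\subset\bN^\delta$ be finite and non-empty. The Brunn--Minkowski inequality for $G+[0,1]^\delta$ and $G'+[0,1]^\delta$ reads
$$\rho(G+G'+\{0,1\}^\delta)\geq\rho(G)+\rho(G').$$
Put $C=l^n+(n+2)l$. Fix $\alpha$ and write $\rho=\rho(\Gamma_k^\alpha)$. Let $j=k-C-i\geq l$ with $i\geq1$. We have
$$\Gamma_j^\alpha+\Gamma^0_{k-j-nl}+\{0,1\}^\delta\subset\Gamma_k^\alpha.$$
If $\Gamma_j^\alpha\neq\emptyset$, this and \eqref{restricted} give $\rho(\Gamma_j^\alpha)\leq\rho-i$. Therefore
$$\sum_{l\leq j<k-C}\#\Gamma_j^\alpha\leq\sum_{1\leq i\leq\rho}\frac{(\rho-i)^\delta}{\delta!}\leq\frac{\rho^{\delta+1}}{(\delta+1)!}.$$
Among the subsets of $\mathbb R_{\geq0}^\delta$ of volume $\rho^\delta/\delta!$, the simplex $\{\sum\xi_i\leq\rho\}$ minimizes the integral of $\sum\xi_i$. Applying this to $\Gamma_k^\alpha+[0,1]^\delta$, we get
\begin{equation}\label{moment}
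\sum_{\beta\in\Gamma_k^\alpha}\Bigl(|\beta|+\frac\delta2\Bigr)\geq\frac{\delta\rho^{\delta+1}}{(\delta+1)!}\geq\delta\sum_{l\leq j<k-C}\#\Gamma_j^\alpha.
\end{equation}

Let $\bs$ be a basis of $R_k$ with distinct exponents $\nu(s_i)=(\alpha^{(i)},\beta^{(i)})$, and let $p=p(\bs,v)$. Multiply \eqref{moment} by $e^{-\langle w,\alpha\rangle/k}/Q_k$ and sum over $\alpha$. By \eqref{slices} and Lemma \ref{Q} with $c=1$, we obtain
\begin{equation}\label{excess}
\frac tk\sum_ip_i|\beta^{(i)}|\geq\delta\Bigl(\frac{1+\theta(t)}2-\frac t{2k}\Bigr)>\delta
\end{equation}
for $k\gg0$. The bound on $k$ is independent of $v$ and $z$, because $C$ is.

\smallskip
\emph{Step 4: perturbation.} For $\epsilon>0$, let $v_\epsilon\in\VV_z$ be the monomial valuation at $z'$ with weights $w_i$ on the $y_i$ and weight $\epsilon$ on each $u_i$. Near $z'$ the divisors $u_i=0$ are not components of $E$, so they are not exceptional over $Y$. Hence $A_Y(v_\epsilon)=A_Y(v)+\delta\epsilon$. The numbers $\langle w,\alpha\rangle$ form a discrete set, so $v_\epsilon(s_i)=v(s_i)+\epsilon|\beta^{(i)}|$ for small $\epsilon$. By \eqref{excess},
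$$\frac{d}{d\epsilon}\Big|_{\epsilon=0^+}\Phi(\bs,v_\epsilon)=\frac\delta t-\frac1k\sum_ip_i|\beta^{(i)}|<0.$$
Thus $h_k(z)<\Phi(\bs,v)=h_k(x)$, as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{fiber}}

\begin{proof}[Proof of (1)]
Let $m\geq r$ and $x\in Y$. Take $k\gg0$ and a minimizer $v$ for $(k,x)$. Choose $\tau\in R_l$ with $\tau(x)\neq0$. Let $\bs$ be a basis of $R_k$ adapted both to $v$ and to the filtration by the subspaces $\tau^cR_{k-cl}$, where $c\geq 0$ and $k-cl\geq l$. Put $p=p(\bs,v)$ and $\Delta=\Delta(\bs,p)$. By Lemma \ref{key}(3), Proposition \ref{point} and Lemma \ref{lc center}, the pair $(Y,\Delta)$ is lc at $x$ and $\{x\}$ is an lc center.

Let $c_i$ be the largest $c$ as above with $s_i\in\tau^cR_{k-cl}$. Since $v(\tau)=0$, the sections $s_i/\tau^c$ with $c_i\geq c$ form a basis of $R_{k-cl}$ adapted to $v$. Hence
$$\theta':=\frac{tl}k\sum_ip_ic_i=\frac{tl}k\sum_{c\geq1}\frac{Q_{k-cl}}{Q_k}>1$$
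by Lemma \ref{Q}. The divisor $\Delta'=\Delta-\frac{\theta'}l\dv(\tau)$ is effective and agrees with $\Delta$ near $x$. Moreover $\Delta'\equiv(t-\theta')L$, and $t-\theta'<r\leq m$. So $mL+T-K_Y-\Delta'$ is ample, and $x\notin\Bs|mL+T|$ by Theorem \ref{vanishing}.
\end{proof}

\begin{proof}[Proof of (2)]
Let $m\geq r+1$. By (1), $|mL+T|$ defines a morphism on $Y$, and it is enough to show that this morphism is injective. Let $x\neq y$ be points of $Y$. Take $k$ so large that Proposition \ref{point} applies to both, and let $v$ and $w$ be minimizers for $(k,x)$ and $(k,y)$. By symmetry we may assume that $h_k(x)\geq h_k(y)$.

Let $\bs$ be a basis of $R_k$ adapted to both $v$ and $w$. Put $p=p(\bs,v)$ and $\Delta=\Delta(\bs,p)$. As before, $(Y,\Delta)$ is lc at $x$ and $\{x\}$ is an lc center. Suppose that $(Y,\Delta)$ is lc at $y$. Then Lemma \ref{key} gives
$$h_k(x)=\Ent(p)\leq\Phi(\bs,w)=h_k(y).$$
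So equality holds, and $p(\bs,v)=p(\bs,w)$. This means that $v(s_i)-w(s_i)$ does not depend on $i$. Since $\min_iv(s_i)=\min_iw(s_i)=0$, we get $v(s_i)=w(s_i)$ for all $i$. Hence $v$ and $w$ define the same filtration of $R_k$. In particular, a section of $kL$ vanishes at $x$ if and only if it vanishes at $y$. This is impossible, as $kL$ is very ample.

Thus $(Y,\Delta)$ is not lc at $y$. Since $\Delta\equiv tL$ and $t<m$, Theorem \ref{vanishing} gives a section of $mL+T$ which vanishes at $y$ but not at $x$.
\end{proof}

\section{Proof of the main results}

Let $X$, $L$, $T$ and $d$ be as in Theorem \ref{main}. We use the notation of Subsection \ref{K0}, and put $H=L|_F$ and $\chi(j)=\chi(F,\OO_F(jH))$. If $M\equiv jL$ with $j\geq1$, then $a_*\OO_X(M)$ is a locally free $IT^0$ sheaf of rank $\chi(j)$. Hence
\begin{equation}\label{effective}
|M|\neq\emptyset\iff\chi(j)>0.
\end{equation}
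We distinguish two cases according to the degree of the fiber.

\begin{prop}\label{degree two}
Assume that $d=0$ or $H^d\geq2$, and that $|k_0L|\neq\emptyset$. Then $|mL+T|$ is birational for all $m\geq\max\{3,d+k_0\}$.
\end{prop}
\begin{proof}
We may take $k_0$ minimal. We claim that $m-k_0=j_1+j_2$ for some positive integers $j_1,j_2$ with $\chi(j_1)>0$ and $\chi(j_2)>0$. If $k_0=1$, this follows from \eqref{effective} and $m\geq3$. If $k_0\geq2$, then $d\geq5$ by Lemma \ref{Hilbert}(3). There are at least $d-1$ integers $j$ with $0<j<m-k_0$. By the same lemma, at most $2(\lfloor d/2\rfloor-1)\leq d-2$ of them satisfy $\chi(j)\chi(m-k_0-j)=0$. This proves the claim.

By Theorem \ref{fiber}, $|(m-k_0)H|$ is base point free and $|mH+T|_F|$ is birational; for $d=0$ both statements are trivial. Now apply Theorem \ref{lift} to $M_1=j_1L$, $M_2=j_2L$ and $M_3=k_0L+T$.
\end{proof}

In degree one no section of $L$ is needed. Instead we split off an ample divisor of $A$, as in \cite[Lemma 4.2]{J}.

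\begin{prop}\label{degree one}
Assume that $d\geq1$ and $H^d=1$. Then $d$ is odd, and $|mL+T|$ is birational for all $m\geq d+2=b(d)$.
\end{prop}
\begin{proof}
By Lemma \ref{Hilbert}(2), $d+1=2e$ for an integer $e$. By Theorem \ref{fiber}, $|mH+T|_F|$ is base point free and birational, so we may assume that $q=q(X)>0$. Let $L_B$ be the divisor given by Lemma \ref{action}(2). It is nef, and
$$0<(\sigma^*L)^{d+q}=\binom{d+q}{d}H^d\,L_B^q,$$
so it is ample. The same lemma gives $\pi^*\det a_*\OO_X(jL)\simeq\OO_B(j\chi(j)L_B)$ for $j\geq1$. Define a divisor class on $A$ by
$$D=\sum_{j=1}^e(-1)^{e-j}\binom{2e}{e-j}\det a_*\OO_X(jL).$$
The polynomial $j\chi(j)$ is even of degree $2e$, vanishes at $0$, and has leading coefficient $1/d!$. So \eqref{difference} gives $\pi^*D\sim eL_B$. In particular $D$ is ample.

Put $M_1=mL+T-2a^*D$ and $M_2=M_3=a^*D$. For $i=0,1,2$, the pull-back of $M_1+ia^*D$ to $F\times B$ is numerically the sum of the pull-backs of $mH$ and $(m-2e+ie)L_B$. Since $m>2e$, these three divisors are nef and big. The sheaves $a_*\OO_X(M_1)$ and $\OO_A(D)$ are non-zero and $IT^0$. Both $M_1+M_2$ and $M_1+M_2+M_3=mL+T$ restrict to $mH+T|_F$ on $F$. Hence Theorem \ref{lift} applies.
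\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Propositions \ref{degree two} and \ref{degree one}. We may take $k_0=1$ if $|L|\neq\emptyset$. By \eqref{effective} and Lemma \ref{Hilbert}(3), we may also take $k_0=1$ if $d\leq4$, and $k_0\leq\lfloor d/2\rfloor$ if $d\geq5$. Now (1) follows from $d+1\leq b(d)$ and $5+2=b(5)$, and (2) follows from $b(d)\leq\lfloor3d/2\rfloor$ for $d\geq6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and Corollary \ref{irr}]
We may assume $n\geq 1$. If $n$ is odd, then $b(n)=n+2$. If $n$ is even, then $b(n)=n+1$, and $L^n\geq2$ by Lemma \ref{Hilbert}(2). In both cases Theorem \ref{main2} follows from Theorem \ref{fiber}(2).

For $n\geq2$ we have $2\lfloor n/2\rfloor+1=b(n-1)$. If $n$ is even, this number equals $b(n)$, and the corollary follows from Theorem \ref{main2}. In the other cases it follows from Theorem \ref{main}(1), since $d\leq n-1$.
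\end{proof}

\end{document}
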